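# A proof of Feder's law for random sequential adsorption of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Equal balls arrive at random in $\mathbb R^d$, and each is kept if it overlaps no ball kept earlier. For every $d\ge2$ we prove that the density at time $t$ falls short of the jamming density by $(A+o(1))t^{-1/d}$, where $0<A<\infty$. This is Feder's law (1980). We also prove the logarithmic divergence of the jammed pair correlation at contact predicted by Pomeau and Swendsen, a Fréchet limit law for the jamming time of a torus, and super-exponential decay of correlations at saturation. The proof extends Ritchie's armour of time-decreasing paths to the saturated continuum model and combines it with an average over the diameter of the balls.

## 1. Introduction

Let $\Pi$ be a unit-intensity Poisson process on $\mathbb R^d\times(0,\infty)$, the last coordinate being time. In *random sequential adsorption* (RSA), a point $(x,t)\in\Pi$ is accepted if and only if no earlier accepted point lies at distance less than $1$ from $x$.

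For $t\le\infty$, let $X_t$ be the set of positions accepted by time $t$, and let $\rho(t)$ be its intensity. Put
$$V_t=\{x:\operatorname{dist}(x,X_t)\ge1\},\qquad \Phi(t)=\mathbb P(0\in V_t).$$
Then $\Phi$ is nonincreasing and $\rho(\infty)-\rho(t)=\int_t^\infty\Phi(s)\,ds$. Let $g(r)$ be the pair correlation function of $X_\infty$.

### Previous results

On the basis of simulations, Feder [6] proposed that $\rho(\infty)-\rho(t)$ decays like $t^{-1/d}$. Pomeau [10] and Swendsen [14] gave heuristic derivations, which also predict that $g(r)$ diverges like $-\log(r-1)$. They assume that the late holes in the packing are isolated, and that their linear sizes have a density with a finite positive limit at zero. Both laws are well supported numerically and widely used [5, 15]. Simulations also indicate super-exponential decay of correlations [15], and a median jamming time proportional to the $d$-th power of the volume [4].

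For $d=1$ the model is exactly solvable. Its kinetics, contact singularity and super-exponential decay are known from Rényi [11] and Bonnier, Boyer and Viot [2]. For $d\ge2$ the main rigorous results are the following.

- Penrose [8] proved that the jamming density exists.
- Penrose and Yukich [9] proved limit theorems at finite times.
- Schreiber, Penrose and Yukich [13] proved a central limit theorem and *exponential* decay of correlations at saturation.
- For *lattice* RSA, Ritchie [12] proved super-exponential decay of correlations.

I know of no earlier proof of either law, or even of the exponent $1/d$, in any dimension $d\ge2$.

### New results

Fix $d\ge2$. There are constants $A,A',\beta,c,C\in(0,\infty)$ and $A''\in\mathbb R$, depending only on $d$, for which the following hold.

**Theorem 1 (Feder's law).** As $t\to\infty$,
$$\rho(\infty)-\rho(t)=A\,t^{-1/d}\bigl(1+O(t^{-\beta})\bigr),\qquad \Phi(t)=\frac Ad\,t^{-1-1/d}\bigl(1+O(t^{-\beta})\bigr).$$

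**Theorem 2 (contact singularity).** The function $g$ has a continuous version on $(1,3/2]$, and as $r\downarrow1$,
$$g(r)=A'\log\frac1{r-1}+A''+O\bigl((r-1)^\beta\bigr).$$

**Theorem 3 (jamming time).** Let $\mathcal T_L$ be the time of the last acceptance for RSA on the flat torus of side $L$. For every $x>0$,
$$\lim_{L\to\infty}\mathbb P\bigl(\mathcal T_L\le xL^{d^2}\bigr)=\exp(-Ax^{-1/d}).$$

**Theorem 4 (super-exponential decay).** Let $t\le\infty$ and $r\ge2$. Let $F,F'$ be functions, bounded by $1$, of the restrictions of $X_t$ to two unit balls whose centres are at distance $r$. Then
$$|\operatorname{Cov}(F,F')|\le Ce^{-cr\log r}.$$

Integral formulas for $A$ and $A'$ are given in (15).

### Method

Ritchie observed that the fate of a site is determined by its *armour*, the set of sites reachable along paths of decreasing arrival times. A given path of $n$ sites is decreasing with probability $1/n!$, so the armour is very small. Section 4 carries this over to the continuum at infinite time.

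The main obstacle to Feder's law is that late arrivals might themselves create many tiny holes. To exclude this, we run RSA with all diameters $\sigma\in[1,2]$ on the same input. The armour and a count of records show that, apart from negligible events, only $t^{o(1)}$ local configurations arise (Section 5). Each configuration has a tiny hole only for a short range of $\sigma$. Since changing $\sigma$ is equivalent to rescaling time, atypical holes are negligible on average over time (Section 6). The typical holes can be computed directly (Section 7).

## 2. Conventions

Constants $c,C>0$ may change from line to line. They never depend on $\sigma$ or on the time parameters. We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $|\cdot|$ for volume. The set of positions that have arrived by time $t$ is $\Pi_t$. Let $K$ bound the size of any subset of $B_{20}$ with mutual distances at least $1$. An event is *negligible* if its probability is $O(t^{-10})$, uniformly in $\sigma$. We put $\ell=(\log t)^2$.

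We use the Mecke formula [7]: the expected sum of a function over ordered tuples of distinct points of $\Pi$ equals the integral of its expectation with the tuple inserted into $\Pi$.

For $\sigma\in[1,2]$, define $X_t^\sigma$ and $V_t^\sigma$ using exclusion distance $\sigma$ in place of $1$. A *decreasing path* is a sequence of points of $\Pi$ with decreasing times and spatial steps shorter than $2$. The expected number of decreasing paths with $n$ steps that start in $B_r\times(0,t]$ is
$$|B_r|\,|B_2|^n\,t^{n+1}/(n+1)!.\tag{1}$$
So almost surely only finitely many points can be reached from any point. Recursion over these points defines the process for all $\sigma$ at once, also after finitely many points are inserted.

A *run* is any set of space-time points, over $\mathbb R^d$ or a torus, each marked accepted or rejected in accordance with the RSA rule. When we say that a run on a torus agrees with $\Pi$ over $B_r$, the side of the torus is at least $4r$.

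By *sites* we mean a fixed maximal set of points with mutual distances at least $1$. Each $x$ is assigned a site $v(x)$ with $|x-v(x)|<1$.

## 3. The geometry of late holes

A *simplex* is a set $S$ of between $2$ and $d+1$ affinely independent points. Let $w_S$ be its circumcentre in its affine hull and $R_S$ its circumradius. A finite set $\xi$ is *$\gamma$-generic* if
$$|R_S^2-R_{S'}^2|>\gamma,\qquad \bigl||p-w_S|^2-R_S^2\bigr|>\gamma\tag{2}$$
for all simplices $S\ne S'$ in $\xi$ and all $p\in\xi\setminus S$. Subsets of $\gamma$-generic sets are $\gamma$-generic.

**Lemma 1.** There is $\alpha>0$ such that, for $r,\tau\ge1$ and $0<\gamma<1$,
$$\mathbb P(\Pi_\tau\cap B_r\text{ is not $\gamma$-generic})\le C(r^d\tau)^{2d+2}\gamma^\alpha.$$
For each $\sigma\in[1,2]$, the probability that $\Pi_\tau\cap B_{20}$ contains a simplex with $|R_S^2-\sigma^2|\le\gamma$ is at most $C\tau^{d+1}\gamma^\alpha$.

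*Proof.* The expressions $R_S^2-R_{S'}^2$, $|p-w_S|^2-R_S^2$ and $R_S^2-1$ are rational functions of at most $2d+2$ points, of finitely many types. None vanishes identically, as one sees by sending to infinity a point of $S\triangle S'$, the point $p$, or a point of $S$, respectively.

On a bounded set, the inequality $|P/Q|\le\gamma$ implies $|P|\le C\gamma$. For a nonzero polynomial $P$, the latter holds on a subset of volume at most $C\gamma^\alpha$, by the standard polynomial sublevel estimate (see [3]). Rescale by $r$, respectively by $\sigma$, and apply the Mecke formula. ∎

**Lemma 2.** Let $\gamma$ be sufficiently small, $\delta=\gamma^4$ and $\sigma\in[1,2]$. Suppose that $\xi\subset B_{20}$ is $\gamma$-generic, and that $f=\operatorname{dist}(\cdot,\xi)$ satisfies $f\le\sigma+\delta$ on $B_{10}$. Put
$$D=\{x\in B_5:f(x)\ge\sigma-\delta\}.$$
Then either $D$ is empty, or there is a simplex $S\subset\xi$ of $d+1$ points such that:

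(a) $|R_S^2-\sigma^2|\le C\delta$ and $D\subset B_{C\gamma^2}(w_S)$;

(b) $|p-w_S|\ge R_S+\gamma/7$ for all $p\in\xi\setminus S$;

(c) $B_{\sqrt\gamma}(w_S)\subset\operatorname{conv}S$.

*Proof.* Let $x\in D$, and let $y$ maximise $f(y)-|y-x|^2$ subject to $|y-x|\le1$. Comparison with the value at $x$ gives $|y-x|^2\le2\delta$ and $|f(y)-\sigma|\le\delta$.

Let $N$ be the set of points of $\xi$ nearest to $y$. Then
$$2(y-x)\in\operatorname{conv}\{(y-p)/f(y):p\in N\},$$
since otherwise a separating direction would increase the maximised function. Thus $y$ is within $C\gamma^2$ of $\operatorname{conv}N$. By Carathéodory's theorem, it is within $C\gamma^2$ of $\operatorname{conv}S$ for some affinely independent $S\subset N$. This set has at least two points, because $f(y)\ge1-\delta$.

Since $y$ is equidistant from the points of $S$, its projection on their affine hull is $w_S$. Hence $|y-w_S|\le C\gamma^2$ and $R_S^2=f(y)^2-|y-w_S|^2=\sigma^2+O(\delta)$. By (2), at most one simplex has such a radius. So $S$ does not depend on $x$, and (a) follows.

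For $p\in\xi\setminus S$ we have $|p-w_S|\ge f(y)-C\gamma^2\ge R_S-C\gamma^2$. Thus $|p-w_S|^2-R_S^2>-\gamma$. By (2) this quantity exceeds $\gamma$, which gives (b) because $R_S\le3$.

Suppose $S$ had at most $d$ points. Move from $w_S$ a distance $\gamma/14$ orthogonally to the affine hull of $S$. By (b), the resulting point $z\in B_{10}$ satisfies $f(z)^2=R_S^2+\gamma^2/196>(\sigma+\delta)^2$, a contradiction.

Finally, let $S'$ be a facet of $S$. The squared distance from $w_S$ to its hyperplane is $R_S^2-R_{S'}^2$, which exceeds $\gamma$ by (2). So $B_{\sqrt\gamma}(w_S)$ meets $\operatorname{conv}S$ but none of its facet hyperplanes. This gives (c). ∎

Fix a large constant $M$. For large $\tau$ put
$$\tau_j=\tau^{M^j},\qquad \delta_j=\tau_{j+1}^{-1/(2d)},\qquad\gamma_j=\delta_j^{1/4},\qquad \tau^*=\tau_{K+1}.$$
Thus $\tau=(\tau^*)^\theta$ with $\theta=M^{-K-1}$. Let $G_\tau$ be the event that, for every $0\le j\le K$:

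- $\Pi_{\tau_j}\cap B_{20}$ is $\gamma_j$-generic;
- every point of $B_{10}$ is within $\delta_j$ of a point arriving during $(\tau_j,\tau_{j+1}]$.

The first condition fails with probability at most $C\tau_j^{2d+2-\alpha M/(8d)}$. By a covering argument, the second fails with probability at most $C\delta_j^{-d}\exp(-c\tau_{j+1}^{1/2})$. So for $M$ large enough,
$$\mathbb P(G_\tau^c)\le C/\tau.\tag{3}$$
The event $G_\tau$ does not involve $\sigma$. We write $G_\tau(v)$ for its translate centred at $v$.

**Lemma 3.** Suppose $G_\tau$ holds. For every $\sigma\in[1,2]$ and every run that agrees with $\Pi$ over $B_{20}$, there is $j\le K$ such that $\xi=X^\sigma_{\tau_j}\cap B_{20}$ satisfies the hypotheses of Lemma 2 with $\gamma=\gamma_j$.

*Proof.* At most $K$ points are ever accepted in $B_{20}$. So none is accepted there during one of the $K+1$ intervals $(\tau_j,\tau_{j+1}]$. Every point arriving in $B_{11}$ during that interval is therefore within $\sigma$ of $\xi$. Hence $\operatorname{dist}(\cdot,\xi)\le\sigma+\delta_j$ on $B_{10}$. ∎

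## 4. The armour at saturation

Fix $\sigma$. As in [8, 13], we use a time by which a region is saturated whatever happens far away.

Let $\Theta(v)$ be the least value of $\tau^*$, over sufficiently large $\tau\in2^{\mathbb N}$, for which both of the following hold:

- $G_\tau(v)$ occurs;
- for no $j\le K$ does $\Pi_{\tau_j}\cap B_{20}(v)$ contain a simplex with $|R_S^2-\sigma^2|\le\gamma_j$.

The variable $\Theta(v)$ depends only on the input over $B_{20}(v)$. By (3) and Lemma 1,
$$\mathbb P(\Theta(v)>t)\le Ct^{-\theta}.\tag{4}$$
In any run that agrees with $\Pi$ over $B_{20}(v)$, *no point is accepted in $B_5(v)$ after time $\Theta(v)$*. Indeed, Lemma 3 applies, and conclusion (a) of Lemma 2 is excluded, so $D$ is empty.

**Lemma 4.** Let $\sigma\in[1,2]$ and $r\ge100$. With probability at least $1-Ce^{-cr\log r}$, all runs that agree with $\Pi$ over $B_r$ make the same decisions over $B_{20}$ at all times.

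*Proof.* We may assume that $r$ is large. Call $(x,s)\in\Pi$ *live* if $s\le\Theta(v(x))$. There are finitely many live points over each bounded set. The *armour* is the set of points on decreasing paths of live points that start over $B_{20}$.

Suppose the armour lies over $B_{r/2}$. In each run under consideration, all non-live points over $B_{r/2+2}$ are rejected. Every earlier live neighbour of a point of the armour is itself in the armour. By induction in order of time, the decisions on the armour are the same in all these runs.

It remains to bound the probability that a decreasing live path leads from $B_{20}$ out of $B_{r/2}$. Split such a path at time $\sqrt r$. There are two cases.

*The part with times above $\sqrt r$ leaves $B_{r/4}$.* Then there is a self-avoiding path of $n=\lceil cr\rceil$ sites, starting in $B_{21}$ and with steps at most $4$, all having $\Theta>\sqrt r$. There are at most $C^n$ candidate paths. Each contains $cn$ sites at mutual distances at least $40$, whose variables $\Theta$ are independent. By (4), this case has probability at most $C^n(Cr^{-\theta/2})^{cn}$.

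*That part stays in $B_{r/4}$.* Then the rest is a decreasing path that starts in $B_r\times(0,\sqrt r\,]$ and has at least $n=\lfloor r/8\rfloor-1$ steps. By (1), this case has probability at most $Cr^d(C\sqrt r)^{n+1}/(n+1)!$.

Both bounds are at most $Ce^{-cr\log r}$. ∎

**Proof of Theorem 4.** We may assume $r\ge200$. Compute each of $F,F'$ using only the input within distance $r/2$ of the centre of its ball. The resulting variables are independent. By Lemma 4, they agree with $F,F'$ outside an event of probability at most $Ce^{-cr\log r}$. ∎

## 5. Few configurations occur as the diameter varies

**Lemma 5.** Fix $\zeta\in(0,1)$. For large $t$ there is a random family $\mathcal H$ of at most $t^\zeta$ subsets of $B_{20}$, each of size at most $K$, with the following properties. It is a function of $\Pi$ that does not depend on $\sigma$. For each $\sigma\in[1,2]$, the event $\{X_t^\sigma\cap B_{20}\notin\mathcal H\}$ is negligible.

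*Proof.* Constants in this proof may depend on $\zeta$. Restrict $\Pi$ to the centred cube of side $L=4\log t$ and identify opposite faces. By Lemma 4 with $r=\log t$, it suffices to treat RSA on this torus.

Put $t_0=t^{\zeta/4}$. If more than $m$ points are accepted after time $t_0$, then at least $cm$ sites at mutual distances at least $40$ have $\Theta>t_0$. This has probability at most $(CL^dt_0^{-\theta})^{cm}$. Fix a constant $m=m(\zeta,d)$ that makes it negligible.

Condition on the arrival times. Let $P_1,\dots,P_N$ be the positions arriving by time $t$, in order, and let $P_1,\dots,P_n$ be those arriving by time $t_0$. They are independent and uniform. Outside a negligible event, $1\le n\le t^{\zeta/3}$ and $N\le t^2$.

As $\sigma$ varies, the graph on $P_1,\dots,P_n$ that joins points at distance less than $\sigma$ takes at most $\binom n2+1\le n^2$ values. So the family $\Xi$ of possible configurations at time $t_0$ has at most $n^2$ members.

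Let $\xi\in\Xi$, and let $J\subset\{n+1,\dots,N\}$ have at most $m$ elements. Write $\xi_J=\xi\cup\{P_i:i\in J\}$ and $i_0=\max(J\cup\{n\})$. Call $i>i_0$ a *record for $(\xi,J)$* if
$$\operatorname{dist}(P_i,\xi_J)>\operatorname{dist}(P_{i'},\xi_J)\quad\text{for all }i_0<i'<i.$$
If the configuration after arrival $i_0$ is $\xi_J$, then the next accepted point is the first one at distance at least $\sigma$ from $\xi_J$. **Its index is a record, whatever the value of $\sigma$.**

Given $P_1,\dots,P_{i_0}$, these distances are independent with a common continuous law. The record indicators are therefore independent, with means $1,\frac12,\frac13,\dots$. The number $\mathcal R$ of records thus satisfies $\mathbb E2^{\mathcal R}\le N+1$, so
$$\mathbb P(\mathcal R>\ell)\le(N+1)2^{-\ell}.$$
There are at most $n^2(N+1)^m$ pairs $(\xi,J)$. Outside a negligible event, each of them has at most $\ell$ records.

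Now start from any $\xi\in\Xi$ with $J=\emptyset$, and add a record for the current pair to $J$, at most $m$ times. This produces at most $n^2(m+1)\ell^m\le t^\zeta$ sets $\xi_J$. Let $\mathcal H$ consist of those of their intersections with $B_{20}$ that have at most $K$ points. If the bounds on $n$, $N$ or the record counts fail, put $\mathcal H=\emptyset$. ∎

## 6. Almost every late hole is a cage

Let $u=(u_0,\dots,u_d)$ be a tuple of unit vectors, $Y\subset\mathbb R^d$ a locally finite set, and $T\ge2$. We call $(u,Y)$ a *$T$-cage* if

- **(C1)** $|y|\ge1+1/T$ for all $y\in Y$;
- **(C2)** $\operatorname{dist}\bigl(z,\{u_0,\dots,u_d\}\cup Y\bigr)\le1-|z|/T$ for all $|z|\le1$.

Letting $z\to0$ in (C2) and using (C1) gives
$$\max_i\,u_i\cdot e\ge1/T\quad\text{for every unit vector }e.\tag{5}$$

Fix a sufficiently small $\eta=\eta(d)>0$. For large $t$ we use the parameters
$$T\in[t^\eta,t^{2\eta}],\qquad \varepsilon=T^2t^{-1/d},\qquad h=(\ell/t)^{1/d},\qquad\kappa=\eta\theta/2,\qquad\tau=t^\kappa.$$
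Then $\tau^*=t^{\eta/2}$. All estimates below are uniform in $T$.

Let $U_t$ be the event that every point of $B_{10}$ is within $h$ of $\Pi_t$. Its complement is negligible. On $U_t$,
$$\operatorname{dist}(\cdot,X_t^\sigma)\le\sigma+h\quad\text{on }B_{10},\text{ for every }\sigma.\tag{6}$$

For $s\ge t$, let $\mathcal C_s$ be the event that $0\in V_s$ and
$$X_T=\{(1+q_i)u_i:0\le i\le d\}\cup Y,\quad\text{where }q\in[0,\varepsilon]^{d+1}\text{ and }(u,Y)\text{ is a $T$-cage}.\tag{7}$$
We call the points $(1+q_i)u_i$ the *vertices*. They are unique up to order, because $\varepsilon<1/T$.

For an interval $I\subset[1,2]$, define the number of exceptional neighbours of the origin by
$$Z_s(I)=\mathbf 1_{\{0\in V_s\}}\,\#\bigl\{y\in X_s:\ |y|\in I,\text{ and either $\mathcal C_s$ fails or }y\notin X_T\bigr\}.$$

**Proposition 6.** For every interval $I\subset[1,2]$,
$$\int_t^{2t}\mathbb EZ_s(I)\,ds\le C|I|\,t^{-\kappa/2}+Ct^{-9}.$$

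The proof averages over a parameter, in the spirit of Wegner's estimate for random operators [16].

*Proof.* For $x\in B_1$ and $\sigma\in[1,2]$, the map
$$(y,t')\mapsto\bigl((y-x)/\sigma,\ \sigma^dt'\bigr)$$
preserves the law of $\Pi$ and turns exclusion distance $\sigma$ into $1$. Let $Z^{\sigma,x}$ be $Z_{\sigma^dt}(I)$ evaluated on the image of $\Pi$. By the substitution $s=\sigma^dt$, it suffices to show
$$\mathbb E\int_1^2\!\!\int_{B_1}Z^{\sigma,x}\,dx\,d\sigma\le C|I|\,t^{-1-\kappa/2}+Ct^{-10}.\tag{8}$$
Since $Z^{\sigma,x}\le K$, we may discard a negligible event for each $\sigma$.

**Step 1: on $G_\tau\cap U_t$, every $Z^{\sigma,x}$ vanishes.** We may assume $x\in V_t^\sigma$. Take $j$ and $\xi$ from Lemma 3, and write $\gamma=\gamma_j$, $\delta=\delta_j$. Then $x\in D$, so Lemma 2 provides $S=\{x_0,\dots,x_d\}$. Write $w=w_S$ and $R=R_S$.

A point accepted in $B_5$ during $(\tau_j,t]$ would lie in $D$. It would then be within $C\gamma^2$ of $x$, contradicting $x\in V_t^\sigma$. Thus
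$$X_{t'}^\sigma\cap B_5=\xi\cap B_5\qquad(\tau_j\le t'\le t).\tag{9}$$
In particular $R=\operatorname{dist}(w,X_t^\sigma)$, so $R\le\sigma+h$ by (6).

By Lemma 2(c), some $i$ satisfies $(x-w)\cdot(x_i-w)\ge\sqrt\gamma\,|x-w|$. Since $|x-w|\le\sqrt\gamma$, this gives
$$\sigma^2\le|x-x_i|^2\le R^2-\sqrt\gamma\,|x-w|.$$
Therefore
$$\sigma\le R\le\sigma+h,\qquad|x-w|\le5h/\sqrt\gamma.\tag{10}$$

Write $(x_i-x)/\sigma=(1+q_i)u_i$ with $|u_i|=1$. Since $\delta\ge t^{-\eta/(4d)}$, for large $t$ we have
$$0\le q_i\le6h/\sqrt\gamma\le\min(\varepsilon,\delta/4),\qquad T\ge4/\delta,\qquad\tau_j\le T/\sigma^d\le t.$$
Let $Y$ be the image of $X^\sigma_{T/\sigma^d}\setminus S$. By Lemma 2(b), (9) and (10), all its points have norm at least $1+\gamma/16$. This gives (C1).

For (C2), note that $\operatorname{conv}S\supset B_{\sqrt\gamma/2}(x)$. Hence $\max_iu_i\cdot e\ge\sqrt\gamma/6$ for all unit vectors $e$. There are two ranges of $z$.

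- If $|z|\le\sqrt\gamma/6$, then $\min_i|z-u_i|^2\le1-|z|\sqrt\gamma/6$. So $\min_i|z-u_i|\le1-|z|/T$.
- If $\sqrt\gamma/6<|z|\le1$, then $x+\sigma z\in B_5\setminus D$. So $z$ is within $1-\delta/2$ of the image of $\xi$. Replacing each $(1+q_i)u_i$ by $u_i$ increases this distance by at most $\delta/4$, leaving it at most $1-1/T$.

Thus $\mathcal C_{\sigma^dt}$ holds for the image. By (9), all its accepted points of norm at most $2$ at time $\sigma^dt$ were present at time $T$. So $Z^{\sigma,x}=0$.

**Step 2: the event $|V_t^\sigma\cap B_1|>\ell/t$ is negligible.** Divide $(0,t]$ into $K+1$ equal intervals. During one of them, say $(t_1,t_2]$, no point is accepted in $B_{20}$. Then no point arrives in $V_{t_1}^\sigma\cap B_1$ during that interval. On the event in question, this set has volume greater than $\ell/t$. Conditioning on the past at the start of each interval bounds the probability by $(K+1)e^{-\ell/(K+1)}$.

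**Step 3: the contribution of $G_\tau^c$.** Take $\mathcal H$ from Lemma 5 with $\zeta=\kappa/3$. For $\xi\in\mathcal H$, the sets
$$\{x\in B_1:\operatorname{dist}(x,\xi)\ge\sigma\},\qquad\sigma\in[1,2],$$
are nested. Let $D_\xi$ be the union of those with volume at most $\ell/t$. Then $|D_\xi|\le\ell/t$.

After discarding the negligible events of Lemma 5 and Step 2, the double integral in (8) is at most
$$\sum_{\xi\in\mathcal H}\sum_{y\in\xi}\int_{D_\xi}\bigl|\{\sigma\in[1,2]:|x-y|/\sigma\in I\}\bigr|\,dx\ \le\ t^{\kappa/3}\,K\,\frac\ell t\cdot2|I|.$$
By Step 1, we need this bound only on $G_\tau^c$. That event has probability at most $Ct^{-\kappa}$ by (3), which proves (8). ∎

## 7. The contribution of cages

### The limiting quantities

Insert points $(u_0,t_0),\dots,(u_d,t_d)$ into $\Pi$, with the $u_i$ on the unit sphere. Let $Y_T$ be the positions of the *other* points accepted by time $T$. Define
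$$k_T(u)=\int_{[0,T]^{d+1}}\mathbb P\bigl(\text{all inserted points are accepted and }(u,Y_T)\text{ is a $T$-cage}\bigr)\,dt_0\cdots dt_d.$$
Clearly $k_T\le T^{d+1}$. By (C2), a $T$-cage blocks every $z$ with $0<|z|<1+1/T$. So it is almost surely a $T'$-cage at every later time $T'$. Hence $k_T$ is nondecreasing in $T$.

For $q\in[0,\infty)^{d+1}$ let
$$\Delta(u,q)=\{z:z\cdot u_i\le q_i\text{ for all }i\}.$$
Suppose $u$ satisfies (5), so that $\operatorname{conv}u\supset B_{1/T}$. The barycentric coordinates $\lambda_i=\lambda_i(u)$ of the origin then satisfy $\lambda_i\ge1/(2T)$. The map $z\mapsto(z\cdot u_i)_i$ has range $\lambda^\perp$, so $\Delta(u,q)$ is a translate of $(\lambda\cdot q)\Delta(u,\mathbf 1)$. Therefore
$$|\Delta(u,q)|=\nu(u)(\lambda\cdot q)^d,\qquad\text{where }\nu(u)=|\Delta(u,\mathbf 1)|\ge|B_1|.$$

With $du$ denoting product surface measure, put
$$W_T(q)=\frac1{(d+1)!}\int k_T(u)\,e^{-|\Delta(u,q)|}\,du,$$
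$$a_T=\int_{[0,\infty)^{d+1}}W_T(q)\,dq,\qquad\psi_T(x)=(d+1)\int_{[0,\infty)^d}W_T(x,q_1,\dots,q_d)\,dq_1\cdots dq_d.$$
Integrating over the level sets of $\lambda_1q_1+\dots+\lambda_dq_d$ gives
$$\psi_T(x)=\frac1{d!\,(d-1)!}\int\frac{k_T(u)}{\lambda_1\cdots\lambda_d}\int_0^\infty y^{d-1}e^{-\nu(\lambda_0x+y)^d}\,dy\,du.$$
Integration by parts shows that the inner integral has a bounded derivative in $x$. Consequently
$$W_T(q)\le CT^Ce^{-c(\max_iq_i/T)^d},\qquad\psi_T(x)\le CT^Ce^{-c(x/T)^d},\qquad|\psi_T'|\le CT^C.\tag{11}$$

### The pair kernel

Let $\omega$ be the area of the unit sphere and $e$ a unit vector. For $r\in[1,2]$ put
$$\Psi(s,r)=\omega r^{d-1}\int_0^s\mathbb P\bigl(\text{an inserted point $(re,s')$ is accepted, and }0\in V_s\bigr)\,ds',$$
where $V_s$ refers to the process with the insertion. By the Mecke formula,
$$\int_I\Psi(s,r)\,dr=\mathbb E\bigl[\mathbf 1_{\{0\in V_s\}}\#\{y\in X_s:|y|\in I\}\bigr].$$
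Counting each pair of accepted points at the arrival of its later member gives
$$\tfrac12\rho(\infty)^2\,\omega r^{d-1}g(r)=\int_0^\infty\Psi(s,r)\,ds.\tag{12}$$

Decisions depend only on the arrival order and on the *conflict graph*, which joins points at distance less than $1$. Moving the inserted point from $re$ to $r'e$ changes this graph before time $s$ with probability at most $Cs|r-r'|$. So $\Psi(s,\cdot)$ is Lipschitz on $[1,2]$ with constant $C(s+s^2)$.

**Proposition 7.** Uniformly in $T\in[t^\eta,t^{2\eta}]$ and $r\in[1,3/2]$,
$$\int_t^{2t}\bigl|\Phi(s)-a_Ts^{-1-1/d}\bigr|\,ds\le Ct^{-1/d-\kappa/3},$$
$$\int_t^{2t}\bigl|\Psi(s,r)-s^{-1}\psi_T\bigl(s^{1/d}(r-1)\bigr)\bigr|\,ds\le Ct^{-\kappa/3}.$$

*Proof.* Let $s\in[t,2t]$. The exponents $C$ in the factors $T^C$ below depend only on $d$. We take $\eta$ so small that all these factors are at most $t^{1/(2d)}$.

**Survival of a cage.** Condition on the input up to time $T$, and suppose (7) holds. Write $x_i=(1+q_i)u_i$. By (C2), every $z\in V_T\cap B_1$ satisfies $1\le1-|z|/T+\varepsilon$. Together with (C1), this gives
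$$V_T\cap B_1=H:=\{z:|z|\le T\varepsilon,\ |z-x_i|\ge1\text{ for all }i\}.$$
Also by (C2), no point with $1\le|z|\le1+T\varepsilon$ lies in $V_T$, since $T\varepsilon+\varepsilon<1/T$. So no later acceptance outside $H$ can block a point of $H$. The first arrival in $H$ after time $T$ is therefore accepted, and it blocks the origin. The conditional probability that $0\in V_s$ is exactly $e^{-(s-T)|H|}$.

The inequality $|z-x_i|\ge1$ follows from $z\cdot u_i\le q_i$, and it implies $z\cdot u_i\le q_i+|z|^2/2$. By (5), points of $\Delta(u,q)$ have norm at most $T\varepsilon$. So $\Delta(u,q)\subset H$, and the difference lies in $d+1$ slabs of width $(T\varepsilon)^2$ inside a ball of radius $T\varepsilon$. Its volume is at most $C(T\varepsilon)^{d+1}$. Hence
$$e^{-(s-T)|H|}=e^{-s|\Delta(u,q)|}+O(T^Ct^{-1/d}).$$

**Formation of a cage.** By the Mecke formula, the intensity of ordered tuples $(x_i)$ satisfying (7) is given by the integral defining $k_T(u)$, with the points inserted at $x_i$ in place of $u_i$. The cage condition is still imposed on $(u,Y_T)$.

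The two insertions give the same conflict graph up to time $T$, and hence the same $Y_T$, unless one of the following occurs.

- Some $|u_i-u_j|$ is within $2\varepsilon$ of $1$. Such $u$ form a set of measure $O(\varepsilon)$.
- The distance from some point of $\Pi_T$ to some $u_i$ is within $\varepsilon$ of $1$. This has probability $O(T\varepsilon)$.

The Jacobian of polar coordinates is $1+O(\varepsilon)$. So on $\mathcal C_s$, with the vertices labelled uniformly at random, the vector $q$ has sub-probability density
$$W_T(s^{1/d}q)+O(T^Ct^{-1/d}),\qquad q\in[0,\varepsilon]^{d+1}.\tag{13}$$
We have $s^{1/d}\varepsilon\ge T^2$. By (11), extending the main term to the whole orthant changes its integral, and its integrals over the slices $q_0=\text{const}$, by less than any power of $t$.

**The first estimate.** Integrating (13) gives
$$\mathbb P(\mathcal C_s)=a_Ts^{-1-1/d}+O(T^Ct^{-1-2/d}).$$
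If $U_t$ holds and $0\in V_s$, then by (6) some point of $X_s$ has norm in $[1,1+h]$. Thus
$$0\le\Phi(s)-\mathbb P(\mathcal C_s)\le\mathbb EZ_s([1,1+h])+Ct^{-10}.$$
Now integrate over $s$ and apply Proposition 6.

**The second estimate.** Let $I=[r,r+t^{-4}]$. The points counted by $\int_I\Psi(s,r')\,dr'$ are of three kinds.

1. Vertices, on the event $\mathcal C_s$. By (13), their expected number is
$$\int_Is^{-1}\psi_T\bigl(s^{1/d}(r'-1)\bigr)\,dr'+O\bigl(|I|\,T^Ct^{-1-1/d}\bigr).$$
2. Other points of $X_T$, on the event $\mathcal C_s$. Each is accompanied by $d+1$ further points of $\Pi_T$ with norms in $[1,1+\varepsilon]$. Their expected number is at most $CT|I|(T\varepsilon)^{d+1}$, which fits in the same error term.
3. Points counted by $Z_s(I)$.

Divide by $|I|$ and use the Lipschitz bounds for $\Psi$ and $\psi_T$. This gives
$$\bigl|\Psi(s,r)-s^{-1}\psi_T(s^{1/d}(r-1))\bigr|\le CT^Ct^{-1-1/d}+|I|^{-1}\,\mathbb EZ_s(I).$$
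Integrate over $s$ and apply Proposition 6. ∎

## 8. Proofs of Theorems 1 and 2

Let $k,a,\psi$ be the increasing limits of $k_T,a_T,\psi_T$ as $T\to\infty$.

### The limits are finite

Apply Proposition 7, with $r=1$, to both $T=t^\eta$ and $T^2$, and subtract. With $\beta_1=\kappa/(3\eta)$, we get
$$a_{T^2}-a_T\le CT^{-\beta_1},\qquad\psi_{T^2}(0)-\psi_T(0)\le CT^{-\beta_1}.$$
The numbers $a_T$ and $\psi_T(0)$ are finite by (11). Summing along $T,T^2,T^4,\dots$ shows that $a$ and $\psi(0)$ are finite, and that
$$0\le a-a_T\le CT^{-\beta_1},\qquad0\le\psi(x)-\psi_T(x)\le\psi(0)-\psi_T(0)\le CT^{-\beta_1}.$$
The comparison with $x=0$ holds because $k\ge k_T$ and $|\Delta(u,q)|$ increases with $q_0$. It follows that **Proposition 7 holds with $a,\psi$ in place of $a_T,\psi_T$.**

Combine the last display with (11). For small $x$, take $T$ to be a small power of $1/x$. For large $x$, take $T=\sqrt x$. This gives
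$$|\psi(x)-\psi(0)|\le Cx^c\quad(x\le1),\qquad\psi(x)\le Cx^{-c}\quad(x\ge1).\tag{14}$$

### The limits are positive

Let $u^*$ be a regular simplex inscribed in the unit sphere. Its edges are longer than $1$, and $\max_iu_i^*\cdot e\ge1/d$ for all unit vectors $e$.

Choose $b\in(1,2)$ with $b-1/b<1/(2d)$. Let $Y^*$ be a maximal subset of the sphere of radius $b$ such that all mutual distances in $u^*\cup Y^*$ exceed $1$. For each unit vector $e$, maximality gives $p\in u^*\cup Y^*$ with $|be-p|\le1$. For $0\le r\le b$,
$$|re-p|^2=\frac rb|be-p|^2+\Bigl(1-\frac rb\Bigr)|p|^2-r(b-r)\le1+(b-r)\Bigl(b-\frac1b-r\Bigr).$$
So $\operatorname{dist}(z,u^*\cup Y^*)\le1-c$ on the shell $1/(2d)\le|z|\le1$.

Let $(u,Y)$ be a sufficiently small perturbation of $(u^*,Y^*)$. The bound on the shell persists with a smaller $c$, and the mutual distances still exceed $1$. The points of $Y$ have norms between $(1+b)/2$ and $2$. Moreover $\max_iu_i\cdot e\ge1/(2d)$ for all unit $e$, so
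$$\min_i|z-u_i|^2\le1-|z|/(2d)\qquad\text{for }|z|\le1/(2d).$$
Thus all these $(u,Y)$ are $T$-cages for one fixed $T$.

With positive probability, $\Pi_T\cap B_3$ is exactly such a set $Y$. Then all points of $Y$ and all inserted points are accepted. So $k_T>0$ on a neighbourhood of $u^*$, and therefore $a>0$ and $\psi(0)>0$.

### Proof of Theorem 1

Sum the first estimate of Proposition 7 over the intervals $[2^mt,2^{m+1}t]$, $m\ge0$. This gives
$$\rho(\infty)-\rho(t)=da\,t^{-1/d}+O(t^{-1/d-\kappa/3}).$$
Since $\Phi$ is monotone, $\Phi(t)$ lies between its averages over the two intervals of length $t^{1-\kappa/6}$ adjacent to $t$. By Proposition 7, both averages equal $at^{-1-1/d}(1+O(t^{-\kappa/6}))$. The theorem follows with $A=da$. ∎

### Proof of Theorem 2

For $r\in[1,3/2]$ put
$$\mathcal E(s,r)=\Psi(s,r)-\mathbf 1_{\{s\ge1\}}\,s^{-1}\psi\bigl(s^{1/d}(r-1)\bigr).$$
By Proposition 7, $\int_t^\infty|\mathcal E(s,r)|\,ds\le Ct^{-\kappa/3}$ uniformly in $r$. Together with (14), this shows that the integral in (12) converges locally uniformly on $(1,3/2]$. It therefore defines a continuous version of $g$.

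By (14) and the Lipschitz bound for $\Psi$, whenever $t\ge1$ and $t^{1/d}(r-1)\le1$,
$$\int_0^t|\mathcal E(s,r)-\mathcal E(s,1)|\,ds\le Ct^3(r-1)+C\bigl(t^{1/d}(r-1)\bigr)^c.$$
Taking $t=(r-1)^{-1/6}$ gives
$$\int_0^\infty\mathcal E(s,r)\,ds=\int_0^\infty\mathcal E(s,1)\,ds+O((r-1)^c).$$
Finally, by (14),
$$\int_1^\infty\psi\bigl(s^{1/d}(r-1)\bigr)\frac{ds}s=d\int_{r-1}^\infty\psi(x)\frac{dx}x=d\,\psi(0)\log\frac1{r-1}+\text{const}+O((r-1)^c).$$
Substituting in (12) proves the theorem, with $A'=2d\,\psi(0)/(\omega\rho(\infty)^2)$. ∎

### The constants

Define a measure on hole shapes by
$$\mu(du)=\frac{k(u)\,du}{d!\,(d+1)!\;\nu(u)\,\lambda_0(u)\cdots\lambda_d(u)}.$$
Carry out the integrations over $q$, using the symmetry of $k$ and $\sum_i\lambda_i=1$. The total mass of $\mu$ is then seen to be $\psi(0)$, and
$$A=\Gamma\Bigl(1+\frac1d\Bigr)\int\nu^{-1/d}\,d\mu,\qquad A'=\frac{2d}{\omega\,\rho(\infty)^2}\int d\mu.\tag{15}$$

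## 9. Proof of Theorem 3

### Two late points are rarely close

Let $Q^\sigma(t,r)$ be the intensity of ordered pairs of distinct points of $X^\sigma_\infty\setminus X^\sigma_t$ at distance at most $r$. We claim that
$$Q^1(t,3\log t)=o(t^{-1/d}).\tag{16}$$
Scaling gives $Q^1(\sigma^dt,r)=\sigma^dQ^\sigma(t,\sigma r)$. By monotonicity,
$$Q^1(2^dt,\ell)\le2^d\int_1^2Q^\sigma(t,2\ell)\,d\sigma.$$
So it suffices to show that this integral is $o(t^{-1/d})$.

Use the parameters of Section 6. Let $E$ be the event that at least one of the following occurs:

- $G_\tau\cap U_t$ fails, or its translate to some site in $B_{3\ell}$ fails;
- $\Pi_{\tau^*}\cap B_{4\ell}$ is not $5h$-generic.

The event $E$ does not depend on $\sigma$. By (3) and Lemma 1, $\mathbb P(E)\le Ct^{-c}$ if $\eta$ is small enough.

Suppose that $E$ fails, and that $x,x'\in V_t^\sigma$ satisfy $x\in B_1$ and $1\le|x-x'|\le2\ell$. By (10), there are simplices in $\Pi_{\tau^*}\cap B_{4\ell}$ with centres within $o(1)$ of $x$ and $x'$ respectively, and with radii in $[\sigma,\sigma+h]$. These simplices are distinct, and their squared radii differ by at most $5h$. This contradicts genericity. Points accepted after time $t$ lie in $V_t^\sigma$, so
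$$Q^\sigma(t,2\ell)\le C\ell^d\,\mathbb P\bigl(E\cap\{V_t^\sigma\cap B_1\ne\emptyset\}\bigr).$$

Suppose now that $U_t$ holds and $V_t^\sigma\cap B_1\ne\emptyset$. Then $\xi=X_t^\sigma\cap B_{20}$ satisfies $\sup_{B_1}\operatorname{dist}(\cdot,\xi)\in[\sigma,\sigma+h]$. For a given $\xi$, this confines $\sigma$ to an interval of length $h$. Lemma 5, with $\zeta$ small enough, therefore gives
$$\int_1^2Q^\sigma(t,2\ell)\,d\sigma\le C\ell^d\bigl(\mathbb P(E)\,t^\zeta h+t^{-10}\bigr)=o(t^{-1/d}).$$
This proves (16).

### Poisson approximation

Let $t=xL^{d^2}$, so that $L^dt^{-1/d}=x^{-1/d}$. Partition the torus into $O(L^d)$ congruent cubes of diameter less than $1$. Each cube receives at most one accepted point.

Let $J_i$ indicate that cube $i$ receives an accepted point after time $t$ when only the input within distance $\log t$ of its centre is used. By Lemma 4, outside a negligible event $J_i$ equals the corresponding indicator on the torus. The same holds for the process on $\mathbb R^d$ with the same local input. So Theorem 1 gives
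$$\Lambda:=\sum_i\mathbb EJ_i\longrightarrow Ax^{-1/d}.$$

Write $i\sim j$ if the centres of the two cubes are within $2\log t$ of each other. Each $J_i$ is independent of the family $\{J_j:j\not\sim i\}$. The Chen–Stein bound [1, Theorem 1] gives
$$\Bigl|\mathbb P\Bigl(\sum_iJ_i=0\Bigr)-e^{-\Lambda}\Bigr|\le\sum_{i\sim j}\mathbb EJ_i\,\mathbb EJ_j+\sum_{i\sim j,\ i\ne j}\mathbb E[J_iJ_j].$$
The first sum is $O(L^d(\log t)^dt^{-2/d})=o(1)$. The second is at most $L^dQ^1(t,3\log t)+o(1)$, which tends to zero by (16). Finally, $\mathbb P(\mathcal T_L\le t)=\mathbb P(\sum_iJ_i=0)+o(1)$. ∎
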